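\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\bE{\overline{\mathbb{E}}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\med}{med}
\newtheorem{teo}{Theorem}[section]
\newtheorem{defi}[teo]{Definition}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}

\begin{document}
\title{Front Fluctuations and Directed Polymers\\ with Log-Concave Disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the $N$-particle system of Brunet and Derrida, which describes the ground states of a directed polymer on the complete graph. Its scaling limit and its genealogy have been known only for Gumbel disorder, where the model is exactly solvable. We prove universality for log-concave disorder under a mild condition, satisfied in particular by the Gaussian and exponential laws. On an explicit time scale $T_N$, the front converges to a universal L\'evy process and the tree of ground states converges to the Bolthausen--Sznitman coalescent. We also find the diffusion constant, and the speed to the precision needed to centre the L\'evy limit. The time scale is not universal: it is $\log N$ for exponential disorder, $(\log N)^2/2\pi^2$ for Gaussian disorder, and every power of $\log N$ with exponent in $[1,3)$ occurs.
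\end{abstract}

\section{Introduction}

The mean-field directed polymer \cite{CD} lives on the planes $\{1,\dots,N\}\times\{t\}$, $t\in\N$. Any two sites of consecutive planes are joined by an edge. The edge from $(j,t-1)$ to $(i,t)$ carries the energy $-\xi_{ji}(t)$, where the $\xi_{ji}(t)$ are independent copies of a random variable $\xi$. At zero temperature the polymer follows the directed path of lowest energy, its ground state. For large $N$, one would like to know the energy per unit length, the fluctuations of the energy, and the tree formed by the ground states with different endpoints.

These are questions about the particle system
\begin{equation}\label{model}
X_i(t+1)=\max_{1\le j\le N}\big\{X_j(t)+\xi_{ji}(t+1)\big\},\qquad 1\le i\le N,
\end{equation}
since $-X_i(t)$ is the lowest energy of a path ending at $(i,t)$, with initial energies $-X_j(0)$. We call the maximizing $j$ the \emph{parent} of $(i,t+1)$. Ground states are then ancestral lines. The particles travel together as a front.

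\begin{defi}[Front Speed and Diffusion Constant]
For fixed $N$, let
$$v_N=\lim_{t\to\infty}\frac1t\max_iX_i(t)\quad\text{a.s.},\qquad D_N=\lim_{t\to\infty}\frac1t\Var\big(\max_iX_i(t)\big).$$
\end{defi}
Both limits exist by the renewal structure found in \cite{CQR}. For $D_N$ we do not need this fact, as our estimate holds for the upper and lower limits.

When $\xi$ has the Gumbel law, $\log\sum_ie^{X_i(t)}$ is a random walk. Brunet and Derrida \cite{BD04} deduce that, with $\gamma$ denoting Euler's constant,
\begin{equation}\label{gumbel}
v_N=\log N+\log\log N+\frac{\log\log N+1-\gamma+o(1)}{\log N},\qquad D_N\sim\frac{\pi^2}{3\log N}.
\end{equation}
For the same law, Comets, Quastel and Ram\'irez \cite{CQR} obtain a scaling limit of the front, and Cortines \cite{C16} proves that the genealogy converges to the Bolthausen--Sznitman coalescent. A solvable analogue at positive temperature is studied in \cite{CMR}.

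Much less is known without solvability. The front profile is found in \cite{CQR} for small perturbations of the Gumbel law. The leading behavior of the speed is known for some laws with an atom at the top of their support \cite{CQR,C14} and for laws attracted to the reversed Weibull distribution \cite{CC}. The scaling limit for any law other than the Gumbel is stated as an open question in \cite{CQR}.

There are precise predictions for general noisy pulled fronts. Brunet and Derrida \cite{BD97} compute the speed from the linearized dynamics in an interval of length $\log N$. With Mueller and Munier \cite{BDMM06,BDMM07}, they argue that rare particles far ahead of the front produce its fluctuations and a Bolthausen--Sznitman genealogy, on the time scale $(\log N)^3$; see \cite{BDS} for polymers. The first correction to the speed is proved in \cite{BG} for branching random walks with selection and in \cite{MMQ} for the noisy Fisher--KPP equation. Berestycki, Berestycki and Schweinsberg \cite{BBS} obtain the genealogy of branching Brownian motion with absorption, and Maillard \cite{M} the L\'evy limit for branching Brownian motion with selection. These results do not apply to (\ref{model}), where the number of offspring diverges and selection takes place site by site.

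\medskip

In this paper we answer the three questions for a large class of laws. Let $\xi$ have a log-concave density and let $\Lambda(\lambda)=\log\E e^{\lambda\xi}$. As in \cite{CC}, let $\lambda_N>0$ be the unique solution of $\lambda\Lambda'(\lambda)-\Lambda(\lambda)=\log N$, and set
$$v_N^*=\Lambda'(\lambda_N),\qquad \sigma_N^2=\lambda_N^2\Lambda''(\lambda_N).$$

{\bf Assumption (A).} The density of $\xi$ is log-concave and $\sigma_N\ge(\log\log N)^5$ for all large $N$.

\medskip

Let $f$ be the density of $\eta=\lambda_N(\xi-v_N^*)$. Then $k(z)=Ne^zf(z)$ is a log-concave probability density with mean zero and variance $\sigma_N^2$. Put $L=\log N$, and let $\rho_N$ and $\psi>0$ solve the principal eigenvalue problem
\begin{equation}\label{eigen}
\int_0^Lk(y-x)\psi(y)\,dy=\rho_N\psi(x)\ \text{ on }[0,L],\qquad\int_0^L\psi(y)\psi(L-y)\,dy=1.
\end{equation}
Our results are expressed through $\rho_N$ and
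$$T_N=\frac1{\psi(0)\psi(L)},\qquad\kappa_N=\log\frac{\psi(0)}{\psi(L)}-T_N\log\rho_N\int_0^L\psi'(y)\psi(L-y)\,dy.$$
We write $a_N\asymp b_N$ when the ratio stays between two positive constants. The initial positions $X(0)\in\R^N$ are arbitrary.

\begin{teo}\label{teo:speed}
Under Assumption (A), $T_N\asymp(\log N)^3/\sigma_N^2$, the sequence $\kappa_N$ is bounded, and
\begin{equation}\label{speed}
v_N=v_N^*+\frac1{\lambda_N}\Big(\log\rho_N+\frac{\log T_N+1-\gamma+\kappa_N+o(1)}{T_N}\Big).
\end{equation}
If moreover $\sigma_N=o(\log N)$, then
\begin{equation}\label{diffusive}
\log\rho_N\sim-\frac{\pi^2\sigma_N^2}{2(\log N)^2},\qquad T_N\sim\frac{(\log N)^3}{\pi^2\sigma_N^2}.
\end{equation}
\end{teo}

Let $\med X(t)$ be a median of the $N$ positions, and let $\mathcal S$ be the centred L\'evy process with
$$\log\E e^{i\omega\mathcal S_1}=\int_0^\infty\big((1+r)^{i\omega}-1-i\omega\log(1+r)\big)\frac{dr}{r^2}.$$

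\begin{teo}\label{teo:fluct}
Under Assumption (A),
\begin{equation}\label{diffconst}
D_N\sim\frac{\pi^2}{3\lambda_N^2T_N}.
\end{equation}
There are constants $a_N$, depending on $X(0)$, such that the finite-dimensional distributions of
$$\lambda_N\big(\med X(\lfloor sT_N\rfloor)-v_N\lfloor sT_N\rfloor\big)-a_N,\qquad s>0,$$
converge to those of $\mathcal S$. At time $t=\lfloor sT_N\rfloor$, the empirical distribution function of the points $\lambda_N(X_i(t)-\med X(t))$ converges in probability to $y\mapsto2^{-e^{-y}}$.
\end{teo}

The Bolthausen--Sznitman coalescent is the Markov process on partitions in which, among $b$ blocks, each set of $l\ge2$ blocks merges at rate $\int_0^1p^{l-2}(1-p)^{b-l}dp$.

\begin{teo}\label{teo:tree}
Suppose that Assumption (A) holds and $t_N/T_N\to\infty$. Fix $b\ge2$. Let $\Pi_N(u)$ be the partition of $\{1,\dots,b\}$ in which $i$ and $j$ are equivalent when $(i,t_N)$ and $(j,t_N)$ have the same ancestor at time $t_N-u$. Then the finite-dimensional distributions of $\Pi_N(\lfloor sT_N\rfloor)$, $s\ge0$, converge to those of the Bolthausen--Sznitman coalescent.
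\end{teo}

For standard Gaussian disorder, $\lambda_N=v_N^*=\sigma_N=\sqrt{2\log N}$, and we get
$$T_N\sim\frac{(\log N)^2}{2\pi^2},\qquad\sqrt{2\log N}-v_N\sim\frac{\pi^2}{\sqrt2(\log N)^{3/2}},\qquad D_N\sim\frac{\pi^4}{3(\log N)^3}.$$
So the Gaussian polymer has neither the time scale of the solvable model nor that of Fisher--KPP fronts.

The picture behind the proof is that of \cite{BDMM06,BDMM07}, and weighting particles by a principal eigenfunction is an idea of \cite{BBS}. Two features of (\ref{model}) keep the argument short. The ends of the front need only be located up to $o(\sigma_N)$, and crude bounds achieve this. Also, the model is invariant under time reversal, so the estimates on the front also describe the ancestral lines.

The paper is arranged in the following way. Section \ref{sec:walk} studies (\ref{eigen}), and Section \ref{sec:profile} shows that the particles follow the linearized dynamics over short times. Theorems \ref{teo:speed} and \ref{teo:fluct} are proved in Section \ref{sec:speed}, and Theorem \ref{teo:tree} in Section \ref{sec:tree}. Section \ref{sec:concl} gives further examples.

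\section{The linearized front}\label{sec:walk}

From now on Assumption (A) holds, $N$ is large, and we often drop the index $N$. Constants $c,C>0$ and all error terms are uniform in the initial positions. We set
$$\tau=(L/\sigma)^2,\qquad n=\lceil\tau\log L\rceil,\qquad\delta=(\log L)^2,\qquad\eps=(\log L)^{-3},$$
so that $\delta/\sigma\le\eps$ and $\eps\delta\to0$. Let $I=[0,L]$, $I_+=[-\delta,L+\delta]$ and $I_-=[\delta,L-\delta]$. A quantity is \emph{negligible} if it is $O(e^{-c\delta})$. It remains so after multiplication by any power of $L$.

We use standard properties of log-concave functions. They are unimodal, and their marginals are log-concave \cite{Pr}; this covers convolutions, distribution functions and tails. A centred log-concave density $k$ of variance $\sigma^2$ satisfies, with absolute constants (see \cite[Section 5]{LV}),
\begin{equation}\label{lc}
\sigma k(\sigma z)\le\min(1,Ce^{-c|z|})\ \text{ for all }z,\qquad\sigma k(\sigma z)\ge c\ \text{ for }|z|\le1/9.
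\end{equation}
Since $\int e^{-z}k(z)dz=N$, the lower bound gives $\sigma\le CL$, that is, $\tau\ge c$.

\subsection{Random Walk in an Interval}

Let $S$ be a random walk with step density $k$. For an interval $J$ and $x,y\in\R$, let $p_t^J(x,y)$ be the density of $S_t$ at $y$ on the event $\{S_1,\dots,S_{t-1}\in J\}$, when $S_0=x$. Put $h_J(x)=1+\dist(x,J^c)/\sigma$. The next estimates are classical for a fixed step law; we need them uniformly.

\begin{lem}\label{lem:heat}
Let $J$ have length between $L/2$ and $2L$. There is an integer $t_*\asymp\tau$ such that, for $x,y\in J$ and $t\ge1$,
$$p_t^J(x,y)\le C\,\frac{h_J(x)h_J(y)}{\sigma t^{3/2}},\qquad p_{t_*}^J(x,y)\asymp\frac{h_J(x)h_J(y)}{L\tau}.$$
\end{lem}
\begin{proof}
Rescale so that $\sigma=1$ and $J=[0,\ell]$, with $\ell\asymp\sqrt\tau$. Let $\zeta$ be the exit time from $[0,a]$, $a\ge1$. The tails of a step are log-concave, so its excess over a level $u\ge0$, given that it exceeds $u$, decreases stochastically in $u$. Hence, given the exit time, the earlier path and the side of exit, the overshoot has second moment at most $C$. Optional stopping for $S_t$ and $S_t^2-t$ gives, for $x\in[0,a]$,
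\begin{equation}\label{ruin}
\P_x(S_\zeta>a)\asymp(1+x)/a,\qquad\E_x\zeta\le C(1+x)a.
\end{equation}
(For the lower bound when $x\le1$, first make a step in $[1/18,1/9]$.) Taking $a=\sqrt t$, the walk stays nonnegative for $t$ steps with probability at most $C(1+x)/\sqrt t$. All this also holds for $-S$.

Cut a path of length $t\ge3$ into three nearly equal parts and reverse the last one. The outer parts stay in $J$ with probabilities at most $Ch_J(x)/\sqrt t$ and $Ch_J(y)/\sqrt t$. The increment over the middle part has density at most $C/\sqrt t$, by (\ref{lc}). This proves the upper bounds, the case $t\le2$ being trivial.

For bounded $\ell$ the lower bound follows from (\ref{lc}), using a fixed large number of steps of size at most $1/9$. Let $\ell$ be large and $J'=[\ell/4,3\ell/4]$. By (\ref{ruin}), for a large constant $A$, the walk from $x$ enters $J'$ by time $A\ell^2$ without leaving $J$ with probability at least $ch_J(x)/\ell$. The same holds for the reversed walk from $y$.

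Now let $z\in J'$ and $\ell^2\le t\le(2A+2)\ell^2$. By the invariance principle, which is uniform thanks to (\ref{lc}), $p_t^J(z,\cdot)$ gives mass at least $c$ to each component of $J\setminus J'$. This function is log-concave, hence unimodal, so it is at least $c/\ell$ on $J'$. Take $t_*=\lceil(2A+1)\ell^2\rceil$ and decompose paths at their first and last visits to $J'$.
\end{proof}

By Lemma \ref{lem:heat} and Jentzsch's theorem, the kernel $k(y-x)$ on $J$ has a principal eigenvalue $\rho_J\le1$ and a positive eigenfunction $\psi_J$, unique up to a factor. Its reflection $\psi_J^*$ about the centre of $J$ is the left eigenfunction. Normalize by $\int_J\psi_J\psi_J^*=1$. The eigenvalue equation for $p^J_{t_*}$ gives
\begin{equation}\label{size}
\psi_J\asymp\psi_J^*\asymp h_J/\sqrt{L\tau},\qquad0\le-\log\rho_J\le C/\tau.
\end{equation}
The Markov kernel $\rho_J^{-t}p_t^J(x,y)\psi_J(y)/\psi_J(x)$ has invariant density $\psi_J\psi_J^*(y)$, and is comparable to it at $t=t_*$. Doeblin's argument gives exponential convergence in total variation. Applying $t_*$ further steps, we obtain
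\begin{equation}\label{mix}
p_t^J(x,y)=\rho_J^t\psi_J(x)\psi_J^*(y)\big(1+O(e^{-ct/\tau})\big),\qquad x,y\in J,\ t\ge t_*.
\end{equation}

\subsection{The Principal Eigenfunction}

We extend $\psi=\psi_I$ to $\R$ by the constants $\psi(0)$ on the left and $\psi(L)$ on the right. We set $\psi^*(y)=\psi(L-y)$ and $\hat\psi(x)=\rho^{-1}\int_Ik(y-x)\psi(y)dy$, so that $\hat\psi=\psi$ on $I$. From (\ref{size}) and (\ref{lc}),
\begin{equation}\label{psi}
T\asymp L\tau,\qquad\psi\asymp\frac{h_I}{\sqrt T}\le\frac C{\sqrt L},\qquad\int_\R k(y-x)\psi(y)dy\le C\psi(x),\qquad\rho^n\ge L^{-C}.
\end{equation}
The next result says that moving the ends of $I$ by $\delta$ has almost no effect over times of order $n$.

\begin{prop}\label{prop:kernel}
We have $|\psi'|\le C/(\sigma\sqrt T)\le C\psi/\sigma$, and $\hat\psi=(1+O(\eps))\psi$ on $I_+$. For $n/2\le t\le3n$ and $x,y\in I_+$,
\begin{equation}\label{kernel}
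p_t^{I_\pm}(x,y)=(1+O(\eps))\,\rho^t\psi(x)\psi^*(y).
\end{equation}
\end{prop}
\begin{proof}
Unimodality and (\ref{lc}) give $\int(1+|z|/\sigma)|dk|(z)\le C/\sigma$. As $\psi(x+z)\le C\psi(x)(1+|z|/\sigma)$, we get $|\hat\psi'|\le C\psi/\sigma$ on $\R$, and the claim on $\hat\psi$ follows.

By (\ref{mix}), $\psi$ is a limit of log-concave functions on $I$. Comparing its values at $x/2$, $x$ and $(x+L)/2$ gives $|(\log\psi)'(x)|\le C/\dist(x,I^c)$. Together with the previous bound, this gives $|\psi'|\le C\psi/(\sigma h_I)\le C/(\sigma\sqrt T)$.

Apply (\ref{mix}) with $J=I$ at time $t-2$ and add one step at each end. This proves (\ref{kernel}) for $p_t^I$. Since $p^{I_-}\le p^I\le p^{I_+}$, it remains to compare the outer terms. Let $J=I_+$ and $a_s=\sigma^{-1}s^{-3/2}+T^{-1}$. Lemma \ref{lem:heat} and (\ref{mix}) give $p_s^J(x,y)\le C\rho_J^sh_J(x)h_J(y)a_s$ for all $s\ge1$. A union bound over the visits to $I_+\setminus I_-$ yields
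\begin{align*}
(p_t^{I_+}-p_t^{I_-})(x,y)&\le C\delta\rho_J^th_J(x)h_J(y)\sum_{s=1}^{t-1}a_sa_{t-s}\\
&\le C\Big(\frac\delta\sigma+\frac{\delta n}T\Big)\frac{\rho_J^th_J(x)h_J(y)}T\le C\eps\,p_t^{I_+}(x,y).\qedhere
\end{align*}
\end{proof}

In particular $\int|\psi'|\psi^*\le C\tau/T$, so $\kappa_N$ is bounded. Also, a shift of the argument by $O(\delta)$ multiplies $\psi$ by $1+O(\eps)$. We use this last fact freely.

\begin{proof}[Proof of (\ref{diffusive})]
Here $\tau\to\infty$. Write $\rho(\ell)=\rho_{[0,\ell]}$ and let $a\in[1/2,2]$. By (\ref{size}) and (\ref{mix}), the walk started at $aL/2$ stays in $[0,aL]$ for $t\ge C\tau$ steps with probability $\asymp\rho(aL)^t$. Apply the invariance principle at $t=\lfloor A\tau\rfloor$, then let $A\to\infty$. We get $\tau\log\rho(aL)\to-\pi^2/(2a^2)$.

The function $\log\rho(\ell)=\lim_tt^{-1}\log\int_{[0,\ell]^{t+1}}\prod_sk(x_s-x_{s-1})\,dx$ is concave, by \cite{Pr}. Hence the right derivatives in $a$ converge as well, to $\pi^2/a^3$. For $\ell>L$, integrating the equation for $\psi_{[0,\ell]}$ against $\psi^*$ over $I$ gives
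$$\Big(\frac{\rho(\ell)}{\rho(L)}-1\Big)\int_0^L\psi^*\psi_{[0,\ell]}=\int_L^\ell\hat\psi(L-y)\psi_{[0,\ell]}(y)\,dy.$$
As $\ell\downarrow L$, $\psi_{[0,\ell]}\to\psi$ uniformly, by equicontinuity and uniqueness. So the right derivative of $\log\rho(\ell)$ at $L$ is $1/T$, and $L\tau/T\to\pi^2$.
\end{proof}

\section{The front profile}\label{sec:profile}

In this Section we show that the front takes a deterministic shape after $n$ steps, whatever the initial positions. We replace $X_i(t)$ by $\lambda(X_i(t)-v_N^*t)$. The disorder is now $\eta$, with distribution function $F$, and the speed is $v=\lambda(v_N-v_N^*)$. Let $\F_t$ be generated by the disorder up to time $t$. Configurations may have some, but not all, coordinates equal to $-\infty$.

\subsection{Front Position}

\begin{defi}
The weight of a point $y$ is $r(y)=e^{y-L}\psi(y)$. For a configuration $x$, let $\mu_x=N^{-1}\sum_je^{x_j}\delta_{x_j}$, so that $\mu_x(\psi)=\sum_jr(x_j)$. The front position $\Phi(x)$ is the unique $a$ such that $\sum_jr(x_j-a)=1$.
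\end{defi}
The map $\Phi$ commutes with translations. Since $|(\log\psi)'|\le C/\sigma$,
\begin{equation}\label{phi}
\Phi(x)=(1+O(1/\sigma))\log\mu_x(\psi),\qquad|\Phi(x)-\max_jx_j|\le2L.
\end{equation}
Because there are only $N$ particles,
\begin{equation}\label{low}
\mu_x((-\infty,-u])\le e^{-u}.
\end{equation}
We have $\E e^\eta=1/N$, $f(0)\ge c/(N\sigma)$, and $\log F$ is concave. Therefore
\begin{equation}\label{tails}
1-F(z)\le e^{-z}/N,\qquad F(-z)\le e^{-cz/(N\sigma)},\qquad z\ge0.
\end{equation}
An increment of $\max_iX_i$ lies between a maximum of $N$ copies of $\eta$ and a maximum of $N^2$ copies. So
\begin{equation}\label{rough}
\|\Phi(X(t+1))-\Phi(X(t))\|_4\le CL.
\end{equation}

Write $\mu_t=\mu_{X(t)}$. For a set $B$ of initial particles, let $\mu_t^B$ be the part of $\mu_t$ carried by their descendants, and let $w_t^B=k*\mu_t^B$. We omit $B$ when it contains all particles. Define
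$$H_t(y)=\prod_lF(y-X_l(t)),\qquad H_{t,j}(y)=\prod_{l\ne j}F(y-X_l(t)),$$
$$V_t(y)=\sum_l\big(1-F(y-X_l(t))\big)=\int_y^\infty e^{-z}w_t(z)\,dz\le e^{-y}\mu_t(\R).$$
Given $\F_t$, the sites of the next plane are independent, with position distributed according to $H_t$. A site has parent $j$ and position in $dy$ with probability $f(y-X_j(t))H_{t,j}(y)dy$. Hence
\begin{equation}\label{many}
\E[\mu_{t+1}^B(dy)\mid\F_t]=w_t^B(y)\chi_t^B(y)\,dy,\qquad1-V_t\le\chi_t^B\le1,
\end{equation}
where $\chi_t^B(y)$ is a convex combination of the numbers $H_{t,j}(y)$. In particular $\mu_t(\R)$ is a supermartingale.

\subsection{Relaxation of the Profile}

We say that the process is \emph{centred at time $t$} if $\mu_0(\psi)=\rho^{-t}$. This can always be arranged by a translation. For $t\le2n$ it implies $\Phi(X(0))=-t\log\rho+O(\eps)$.

\begin{prop}\label{prop:profile}
Let the process be centred at a time $t\in[n,2n]$. There is an event $\G\in\F_t$, whose complement has negligible probability, such that the following holds with $\bE=\E[\,\cdot\,;\G]$.
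\begin{enumerate}
\item[(a)] For every $B$, with $p=\mu_0^B(\psi)/\mu_0(\psi)$,
\begin{align*}
\bE|w_t^B(y)-p\rho\psi^*(y)|&\le C\eps\psi^*(y),&&y\in I_+,\\
\bE|V_t(y)-\rho\psi(L)e^{-y}|&\le C\eps\psi(L)e^{-y},&&|y|\le\delta.
\end{align*}
\item[(b)] On the whole line, $\bE w_t(y)\le C\psi^*(y)$ and $\bE\mu_t(dy)\le C\psi^*(y)dy$.
\item[(c)] On $\G$ we have $\mu_t(\R)\le e^{\delta/10}$, $-C\eps\le\Phi(X(t))\le\delta/9$, and $V_t(y)\ge ce^{-y}\psi^*(y)$ for all $y\in[-\delta,L+\delta-1]$. Moreover $\bE|\Phi(X(t))|\le C\eps$.
\item[(d)] $\bE\int_{-\delta}^\delta\max_j|H_{t,j}(y)-\exp(-\rho\psi(L)e^{-y})|\,dy\le C\eps\delta$, and likewise for $H_t$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\G_s=\{\max_{u\le s}\mu_u(\R)\le e^{\delta/10}\}$. Since $\mu_0(\R)\le L^C$, the maximal inequality shows that $\P(\G_t^c)$ is negligible. On $\G_t$, no particle exceeds $L+\delta/10$ up to time $t$.

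\emph{Upper bound.} By (\ref{many}), ancestral lines that stay in $I_+$ contribute at most $\int_{I_+}\mu_0^B(dx)p_{t+1}^{I_+}(x,y)$ to $\E w_t^B(y)$. By (\ref{low}), those lying below $-\delta$ at a given time contribute at most $e^{-\delta}$. Since $\psi^*\ge L^{-C}$, (\ref{kernel}) gives
\begin{equation}\label{upper}
\E[w_t^B(y);\G_t]\le(p+C\eps)\rho\psi^*(y),\qquad y\in I_+.
\end{equation}
The same argument at time $t-1$, followed by (\ref{many}), gives $\E[\mu_t(dy);\G_t]\le(1+C\eps)\psi^*(y)dy$ on $I_+$. For $y\notin I_+$, apply (\ref{kernel}) one step earlier and use (\ref{psi}) for the last step. This proves (b) for any $\G\subset\G_t$.

\emph{Lower bound.} Fix $y\in I_+$ and put $\varphi_s=p_{t+1-s}^{I_-}(\cdot,y)\le1$. Let $M_0=\mu_0^B(\varphi_0)$ and $M_s=\mu_s^B(\varphi_s1_{I_-})$ for $1\le s\le t$. On $\G_s$ we have $V_s\le e^{-0.9\delta}$ on $I_-$. Given $\F_s$, the variable $M_{s+1}$ is a sum of independent terms in $[0,e^{-\delta}]$. Thus, on $\G_s$,
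$$\E[M_{s+1}\mid\F_s]\ge M_s-e^{-0.8\delta},\qquad\Var(M_{s+1}\mid\F_s)\le e^{-0.9\delta}.$$
Apply Chebyshev's inequality at each step, then (\ref{kernel}) and (\ref{low}). Outside an event of negligible probability,
\begin{equation}\label{lower}
w_t^B(y)\ge M_t\ge M_0-te^{-\delta/4}\ge(p-C\eps)\rho\psi^*(y).
\end{equation}
Using $|a|=a+2a_-$, the first part of (a) follows from (\ref{upper}) and (\ref{lower}). The second follows by integration, using (b) outside $I_+$.

\emph{The event $\G$.} By (\ref{lower}), the integral $\int_{I_+}((1-C\eps)\rho\psi^*-w_t)_+$ has negligible expectation. Let $\G$ be the part of $\G_t$ on which it is at most $e^{-c\delta}$, with $c$ small. On $\G$, integrating $e^{-z}w_t(z)$ over $[y,y+1]$ gives the bound on $V_t$ in (c). Also $\rho\mu_t(\hat\psi)=\int_Iw_t\psi\ge(1-C\eps)\rho$, whence $\mu_t(\psi)\ge1-C\eps$. The upper bound gives $\bE\mu_t(\psi)\le1+C\eps$. The rest of (c) now follows from (\ref{phi}).

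\emph{Proof of (d).} Let $u(y)=\max_j(1-F(y-X_j(t)))$. The inequalities $-x-x^2\le\log(1-x)\le-x$, valid on $[0,1/2]$, show that $H_t$ and all $H_{t,j}$ are within $2u$ of $e^{-V_t}$. On $\G$,
$$u(y)\le\frac{e^{-y}}{N\sigma}\max_je^{X_j(t)}\le\frac{e^{-y}}\sigma\big(e^{-\delta}+\mu_t([L-\delta,L+\delta])\big).$$
So $\bE u(y)\le C\eps\psi(L)e^{-y}$ by (b). Together with (a), this bounds the integral over $\{y:\psi(L)e^{-y}\le\delta\}$ by $C\eps\delta$. For the other $y$, we have $H_t\le H_{t,j}\le e^{1-V_t}\le e^{1-c\delta}$ by (c).
\end{proof}

\section{Front speed and fluctuations}\label{sec:speed}

In this Section we compute the law of one step of the front with an error $o(1/T)$. Fix $t\ge n$ and put $\theta=-\log\rho$. We translate all positions so that $\Phi(X(t))=\theta$, and call this the \emph{frame of step $t+1$}. In this frame, write $w=w_t$, $\chi=\chi_t$ and
$$r_i=r_i(t+1)=r(X_i(t+1)),\qquad R=\sum_ir_i.$$
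By (\ref{phi}),
\begin{equation}\label{Delta}
\Delta_{t+1}:=\Phi(X(t+1))-\Phi(X(t))-\log\rho=(1+O(1/\sigma))\log R.
\end{equation}
Given $\F_t$, the weights $r_i$ are i.i.d. Let $\nu$ be $N$ times their conditional law. By (\ref{many}),
\begin{equation}\label{nu}
\int\varphi\,d\nu=\int\frac{\varphi(r(y))}{r(y)}\,w(y)\chi(y)\psi(y)\,dy.
\end{equation}
All estimates below are uniform in $t\ge n$.

\subsection{The Distribution of the Weights}

The choice of frame and (\ref{psi}) give the deterministic bounds
\begin{equation}\label{determ}
\mu_t(\R)\le C\sqrt T,\quad w\le C\sqrt T/\sigma,\quad\int w\psi\le C,\quad1-\chi(y)\le V_t(y)\le C\sqrt Te^{-y}.
\end{equation}
Apply Proposition \ref{prop:profile} to the process started at time $t-n$. If $a$ and $w^\circ$ denote $\Phi(X(t))$ and $w_t$ in the centred frame, then $w(y)=e^{\theta-a}w^\circ(y-\theta+a)$. Use (a)--(d) on $\G$ and (\ref{determ}) off $\G$. For every interval $J\subset[-\delta/2,L+\delta/2]$ of length at least $\delta$, we obtain
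\begin{gather}
\E\int_J|w-\psi^*|\le C\eps\int_J\psi^*,\qquad\E\mu_t(\psi1_{[\theta,L+\theta]^c})\le C\delta/T,\label{av1}\\
\E\int_{-\delta/2}^{\delta/2}\big|\chi(y)-\exp(-\psi(L)e^{-y})\big|\,dy\to0.\label{av2}
\end{gather}
We call $[-\delta/2,\delta/2]$ and $[L-\delta/2,L+\delta/2]$ the two \emph{layers}. On them $\psi\psi^*=(1+O(\eps))/T$. So for each layer $J$,
\begin{equation}\label{layer}
\int_Jw\psi\le C\eps,\qquad\E\int_J|w\psi-1/T|\le C\eps\delta/T=o(1/T).
\end{equation}

\begin{lem}\label{lem:weights}
Let $m=\int_{r\le1}r\,\nu(dr)-1$, $\beta=\int(r^2\wedge\sqrt r)\,\nu(dr)$ and $d=\log T-\gamma+\kappa$. Then $|m|+\beta\le C\eps$, and
$$\E\Big|m-\frac dT\Big|=o(1/T),\qquad\E\int(r^2\wedge\sqrt r)\,\Big|\nu(dr)-\frac{dr}{Tr^2}\Big|=o(1/T).$$
\end{lem}
\begin{proof}
Let $y_*=L-\log\psi(L)=L+O(\log L)$, so that $r(y)=e^{y-y_*}$ for $y\ge L$. For $\varphi(r)=r^2\wedge\sqrt r$, the ratio in (\ref{nu}) is at most $e^{-|y-y_*|/2}$. Hence $\beta\le C/\sigma$ by (\ref{determ}).

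Consider the last claim. On $[L,L+\delta/2]$ the two measures are $w\chi\psi\,dy/r(y)$ and $T^{-1}dy/r(y)$, and (\ref{layer}) applies. The region $[L-\delta/2,L]$ contributes $O(\delta T^{-3/2})$, since $r\le\psi(L)$ there. The rest is negligible.

Write $\psi_\theta=\psi(\cdot-\theta)$ and $\hat\psi_\theta=\hat\psi(\cdot-\theta)$. The frame is such that $\rho\mu_t(\psi_\theta)=1$, while $\int_\theta^{L+\theta}w\psi_\theta=\rho\mu_t(\hat\psi_\theta)$. Therefore
$$m=\rho\mu_t(\hat\psi_\theta-\psi_\theta)+\int_\theta^{L+\theta}w(\psi-\psi_\theta)+\int w\psi\big(\chi1_{(-\infty,y_*]}-1_{[\theta,L+\theta]}\big).$$
Up to a negligible error, the first term is at most $C\eps\mu_t(\psi1_{[\theta,L+\theta]^c})$ in absolute value. So it is $O(\eps)$ always, and $o(1/T)$ in mean.

We have $|\psi-\psi_\theta|\le C/(\tau\sigma\sqrt T)$, so the second term is $O(1/\sigma)$. By (\ref{av1}), replacing $w$ by $\psi^*$ in it costs at most $C\eps L\sqrt{\tau/T}/(\tau\sigma\sqrt T)=C\eps/T$ in mean. It then becomes
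$$\int_0^\theta\int_{\theta-s}^L\psi^*(z+s)\psi'(z)\,dz\,ds=\theta\int_0^L\psi^*\psi'+o(1/T).$$

In the third term only the layers matter. Indeed $\int_{-\infty}^{-\delta/2}w\chi\le e^{-\delta/2}$ by (\ref{low}) and (\ref{many}), and $1-\chi$ is negligible above $\delta/2$. So this term is $O(\eps)$. The distribution function $\exp(-\psi(L)e^{-y})$ has mean $\log\psi(L)+\gamma$. By (\ref{av2}) and (\ref{layer}), the term equals, up to $o(1/T)$ in mean,
$$\frac{(\theta-\log\psi(L)-\gamma)+(y_*-L-\theta)}T=\frac{\log T+\log(\psi(0)/\psi(L))-\gamma}T.$$
The three contributions add up to $d/T$.
\end{proof}

Let $R'$ and $R''$ be the sums of the $r_i$ over particles in $[-\delta/3,L-\delta/3]$ and in $(L-\delta/3,L+\delta/2]$, respectively. By (\ref{layer}), $\E[R''\mid\F_t]\le C\eps$ and $\E R''\le C\delta/T$. The conditional variance of $R'$ is at most $Ce^{-\delta/3}$. Its conditional mean differs from $1$ by at most $|m|+\E[R''\mid\F_t]+e^{-\delta/3}$. Since $NV_t(L+\delta/2)$ is negligible, the event
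$$\mathcal E_{t+1}=\big\{R'\ge1/2,\ \max_iX_i(t+1)\le L+\delta/2\big\}$$
fails with negligible probability, and
\begin{equation}\label{R}
\E[\,|R-1|\,;\mathcal E_{t+1}]\le C\delta/T.
\end{equation}

\begin{prop}\label{prop:step}
Let $g(u)$ be $u$, $u^2$ or $e^{i\omega u}-1$, with $\omega$ fixed. Put
$$\mathcal Lg=\int_0^\infty\big(g(\log(1+r))-g'(0)\log(1+r)\big)\frac{dr}{r^2}.$$
Then
$$\E\Big|\E[g(\Delta_{t+1})\mid\F_t]-\frac{g'(0)(d+1)+\mathcal Lg}T\Big|=o(1/T).$$
\end{prop}
\begin{proof}
Let $G$ be a smooth function on $\R$ that vanishes on $(-\infty,0]$ and equals $g\circ\log$ on $[1/2,\infty)$. On $\mathcal E_{t+1}$, (\ref{Delta}) gives $|g(\Delta_{t+1})-G(R)|\le C|R-1|/\sigma$. Everywhere both terms are $O(1+\Delta_{t+1}^2)$. By (\ref{R}) and (\ref{rough}), we may replace $g(\Delta_{t+1})$ by $G(R)$.

We now work conditionally on $\F_t$, and use Lindeberg's replacement method. Let $\bar r=(1+m)/N$, $U_i=\sum_{j<i}r_j+(N-i)\bar r$, and
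$$\mathcal A(u)=\int\big(G(u+r)-G(u)-G'(u)r1_{r\le1}\big)\,\nu(dr).$$
Since $r_i$ is independent of $U_i$,
$$\E G(R)-G(1+m)=\sum_i\E\big[G(U_i+r_i)-G(U_i+\bar r)\big]=\frac1N\sum_i\E\mathcal A(U_i)+O(1/N).$$
The first three derivatives of $G$ are bounded, and $|G(u+r)-G(u)|\le C\sqrt r$. Hence $|\mathcal A(u)-\mathcal A(1)|\le C\beta\min(1,|u-1|)$. The weights not exceeding one have total variance at most $\beta$, and a larger weight occurs with probability at most $\beta$. So $\E\min(1,|U_i-1|)\le C\sqrt\eps$. We conclude that
$$\E[G(R)\mid\F_t]=g'(0)m+\mathcal A(1)+O(\eps|m|+\sqrt\eps\,\beta+1/N).$$
It remains to use Lemma \ref{lem:weights} and $\int_0^\infty(\log(1+r)-r1_{r\le1})r^{-2}dr=1$.
\end{proof}

\subsection{Front Speed and L\'evy Limit}

\begin{proof}[Proof of Theorem \ref{teo:speed}]
By (\ref{phi}) and (\ref{rough}), $v=\lim_t\E\Phi(X(t))/t$. Proposition \ref{prop:step} with $g(u)=u$ gives
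\begin{equation}\label{v}
v=\log\rho+(d+1+o(1))/T,
\end{equation}
which is (\ref{speed}). The other claims were proved in Section \ref{sec:walk}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:fluct}, except (\ref{diffconst})]
Let $Z_t=\Phi(X(t))-\Phi(X(0))-vt$. By Proposition \ref{prop:profile}(c) and (\ref{v}), $Z_n\to0$ in probability. For $t\ge n$, Proposition \ref{prop:step} and (\ref{v}) give
$$\E\Big|\E[e^{i\omega(Z_{t+1}-Z_t)}\mid\F_t]-1-\frac1T\log\E e^{i\omega\mathcal S_1}\Big|=o(1/T).$$
Condition successively over $O(T)$ steps, with $\omega$ piecewise constant in $t$. As $n=o(T)$, the joint characteristic functions of the increments of $Z_{\lfloor sT\rfloor-1}$ converge to those of $\mathcal S$.

By Proposition \ref{prop:profile}(c) and (d), for $t\ge n$, the distribution function $y\mapsto H_t(\Phi(X(t))+\log(\rho\psi(L))+y)$ converges in probability to $\exp(-e^{-y})$. The convergence is uniform, by monotonicity. Given $\F_t$, the vector $X(t+1)$ is an $N$-sample from $H_t$. This proves the claim on the empirical distribution. It also shows that
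$$\med X(t+1)-\Phi(X(t))-\log(\rho\psi(L))+\log\log2\to0$$
in probability, which transfers the L\'evy limit to the median.
\end{proof}

\subsection{Time Reversal and Diffusion Constant}

The constant $D_N$ involves times much longer than $T$, so we must control long-range correlations. We do this by reversing time, a device also used for the KPZ equation on a torus \cite{GK}. For configurations $x,y$, let
$$W_t(x,y)=\max_{j_0,\dots,j_t}\Big\{x_{j_0}+\sum_{s=1}^t\eta_{j_{s-1}j_s}(s)+y_{j_t}\Big\}.$$
This equals $\max_i(X_i(t)+y_i)$ when $X(0)=x$, and it has the same law as $W_t(y,x)$.

\begin{lem}\label{lem:dual}
Let $X$ be centred at time $n$, and let $W=W_{n+1}(X(0),y)$.
\begin{enumerate}
\item[(a)] If $\mu_y(\psi1_{[-\delta/3,L+\delta/3]})\ge1/4$, then on $\G$
$$\P(W\le L-u\mid\F_n)\le\exp(-ce^u),\qquad0\le u\le\delta/2.$$
\item[(b)] If $\Phi(y)=0$, then $\E|W-L|\le C$.
\end{enumerate}
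\end{lem}
\begin{proof}
Let $U(s)=\sum_iV_n(s-y_i)$. Then $1-U(s)\le\P(W\le s\mid\F_n)\le e^{-U(s)}$. For $y_i\in[-\delta/3,L+\delta/3]$, Proposition \ref{prop:profile}(c) gives $V_n(L-u-y_i)\ge ce^ur(y_i)$. This proves (a).

If $\Phi(y)=0$, then (a) applies, by (\ref{low}) and because $r(y_i)\le1$. For $u\ge0$, Proposition \ref{prop:profile}(b) gives
$$\P(W>L+u,\,\G)\le Ce^{-u}\mu_y(\psi(\cdot-u))\le Ce^{-u/2}.$$
The events $\G^c$ and $\{W\le L-\delta/2\}$ have negligible probability. So (b) follows once we know that $\|W\|_2\le L^C$.

The positive part of $W$ is controlled by (\ref{phi}) and (\ref{tails}). For the negative part we count open paths, in the spirit of \cite{CD,C14}. Call an edge open if $\eta\ge-\sigma/9$. By (\ref{lc}) this has probability at least $4K/N$, where $K=e^{\sigma/10}\ge L^2$. If $l\ge1$ sites of a plane are reached by open paths, the number reached in the next plane is binomial with mean at least $\min(N/2,2lK)$. It is at least $\min(N/4,lK)$ except with probability $e^{-cK}$.

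Since $K^n\ge N$, a given site reaches $N/4$ sites after $n$ steps, and any given site after one more, except with probability $(n+1)e^{-cK}$. Apply this to the sites where $X(0)$ and $y$ are maximal. Outside the exceptional event, $W\ge-L^C$. On it, bound $W$ from below using one fixed path; by (\ref{tails}), the value of this path has fourth moment at most $N^C$.
\end{proof}

\begin{prop}\label{prop:drift}
For all configurations $x$ and all $t\ge0$,
$$|\E_x\Phi(X(t))-\Phi(x)-vt|\le C.$$
\end{prop}
\begin{proof}
Let $a_t(x)=\E_x\Phi(X(t))-\Phi(x)$. Condition on $\F_t$, translate, and apply Lemma \ref{lem:dual}(b). We get
$$\E W_{t+n+1}(x,y)=a_t(x)+\Phi(x)+\Phi(y)+L+n\log\rho+O(1).$$
The left side is symmetric in $x$ and $y$, so $a_t(x)=a_t(y)+O(1)$. By the Markov property, $a_{jt}(x)=j(a_t(x)+O(1))$. Divide by $j$ and let $j\to\infty$.
\end{proof}

\begin{proof}[Proof of (\ref{diffconst})]
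Write $Z_t=\mathcal M_t+A_t$, where $\mathcal M$ is a martingale, $A_t=\sum_{s<t}e_s$ and $e_s=\E[Z_{s+1}-Z_s\mid\F_s]$. For $s\ge n$, Proposition \ref{prop:step} and (\ref{v}) give $\E|e_s|=o(1/T)$. Proposition \ref{prop:drift} gives $|\E[A_t-A_s\mid\F_s]|\le C$ for all $s\le t$, and in particular $|e_s|\le C$. Hence
$$\E A_t^2=\sum_{s<t}\E\big[e_s\big((A_t-A_s)+(A_t-A_{s+1})\big)\big]\le C\sum_{s<t}\E|e_s|\le Cn+t\,o(1/T).$$
For $s\ge n$, Proposition \ref{prop:step} with $g(u)=u^2$ gives
$$\E(\mathcal M_{s+1}-\mathcal M_s)^2=\E\Delta_{s+1}^2-\E(e_s+v-\log\rho)^2=\frac{\pi^2/3+o(1)}T,$$
because $\int_0^\infty\log^2(1+r)r^{-2}dr=\pi^2/3$. So the upper and lower limits of $\Var(Z_t)/t$, as $t\to\infty$, are both $(\pi^2/3+o(1))/T$. Use (\ref{phi}) and undo the scaling by $\lambda$.
\end{proof}

\section{The tree of ground states}\label{sec:tree}

In this Section we prove Theorem \ref{teo:tree}. We show that a particle of weight $r$ captures each ancestral line independently with probability close to $r/(1+r)$, and that other mergers are rare.

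Let $i_l(t)$ be the ancestor of $(l,t_N)$ at time $t$. Let $Y_i^l(t)$ be the largest sum of the $\eta$'s along a path from $(i,t)$ to $(l,t_N)$. Then $i_l(t)$ maximizes $X_i(t)+Y_i^l(t)$. The vector $Y^l(t)$ is independent of $\F_t$. As $t$ decreases it evolves like $X$, so Section \ref{sec:profile} applies to it. Translating $X$ or any $Y^l$ does not change the ancestral lines.

Let $\mathcal X$ be generated by all the positions $X_i(t)$. Given $\mathcal X$, the parents of the different sites are independent. The parent of $(i,t+1)$ is $j$ with probability proportional to $f(z-X_j(t))H_{t,j}(z)$, where $z=X_i(t+1)$. This follows from the transition rule stated before (\ref{many}), which depends on the past only through $X(t)$.

\subsection{Three Estimates on Ancestral Lines}

\begin{lem}\label{lem:capture}
Let $t\le t_N-2n-1$, and let $B$ be a set of particles at time $t$, determined by the positions up to that time. Restart the process at time $t$, centre it $n$ steps later, and define $p$ as in Proposition \ref{prop:profile}. Let $q_l$ be the probability that $i_l(t)\in B$, given $\mathcal X$ and the parents of all sites outside the plane $t+n+1$. Then $\E[\,|q_l-p|\mid\F_t]\to0$ uniformly.
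\end{lem}
\begin{proof}
Let $w,w^B,\chi,\chi^B,V$ refer to time $t+n$. Start $Y^l$ at time $t+2n+1$ and centre it $n$ steps later. Write $Y=Y^l(t+n+1)$, and let $\G^*$ be the corresponding good event.

Let $z_l$ be the position of $i_l(t+n+1)$. Then $q_l=q(z_l)$, where $q=w^B\chi^B/(w\chi)$. Fix $u>0$. By Lemma \ref{lem:dual}(a), except with probability $\exp(-ce^u)+o(1)$, the events $\G$ and $\G^*$ hold, no particle exceeds $L+\delta$ at time $t+n+1$, and $\max_i(X_i(t+n+1)+Y_i)\ge L-u$. In that case $z_l\in I_+$, since $\max_iY_i\le L+\delta/10$.

Each $X_i(t+n+1)$ has conditional density $e^{-z}w(z)\chi(z)$. By Proposition \ref{prop:profile}(b),
$$\E[\sharp\{i:Y_i\ge L-u-z\};\G^*]\le C_ue^z\psi(z).$$
Sum over all $i$ with $X_i(t+n+1)+Y_i\ge L-u$, and use the independence of $X$ and $Y$. Conditionally on $\F_t$, we get
$$\E|q_l-p|\le\exp(-ce^u)+o(1)+C_u\,\bE\int_{I_+}|w^B\chi^B-pw\chi|\,\psi.$$
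The region $I_+\setminus I_-$ contributes $O(\delta/T)$ to the last expectation. On $I_-$ the integrand is at most $(|w^B-pw|+wV)\psi$, and $V$ is negligible on $\G$. This region contributes $O(\eps)$, by Proposition \ref{prop:profile}(a). Let $N\to\infty$, then $u\to\infty$.
\end{proof}

\begin{lem}\label{lem:small}
Fix $\alpha\in(0,1)$, and let $n<t\le t_N-n-1$. The probability that $i_1(t+1)\ne i_2(t+1)$ and $i_1(t)=i_2(t)=j$ for some $j$ with $r_j(t)\le\alpha$ is at most $(C\alpha+o(1))/T$.
\end{lem}
\begin{proof}
Let $x=X(t)$ in the frame of step $t$. For $l=1,2$, start $Y^l$ at time $t+n+1$ and centre it $n$ steps later. Write $Y^l=Y^l(t+1)$, with corresponding $V^l$ and $\G^l$. We may work on $\mathcal E_t\cap\G^1\cap\G^2$. Define
$$W_j^l=\max_{j'\ne j,\ i}\{x_{j'}+\eta_{j'i}(t+1)+Y_i^l\},\qquad Q_j^l=V^l(W_j^l-x_j).$$
A merger at $j$ requires two distinct sites $i^1,i^2$ with $x_j+\eta_{ji^l}(t+1)+Y^l_{i^l}\ge W_j^l$ for $l=1,2$. Condition on all the disorder except $(\eta_{ji}(t+1))_i$. By union bounds, the probability of this event is at most each of $1$, $Q_j^1$, $Q_j^2$ and $Q_j^1Q_j^2$. Hence it is at most $\frac12\sum_l(1\wedge Q_j^l)^2$, and we can treat each $l$ separately.

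On $\mathcal E_t$, Lemma \ref{lem:dual}(a) applies to the reversed process and the configuration $x$ with particle $j$ removed. Since $V^l$ is decreasing, on $\mathcal E_t\cap\G^l$ the conditional mean of $(1\wedge Q_j^l)^2$, given $\F_t$ and the disorder after time $t+1$, is at most
\begin{equation}\label{Q}
N^{-2}+C\sum_{1\le u\le\delta/2}\exp(-ce^u)\big(1\wedge V^l(L-u-x_j)\big)^2.
\end{equation}

For $x_j\le L-\delta/3$, use $V^l(y)\le e^{-y+\delta/10}$. The squares in (\ref{Q}), summed over these $j$, are at most $e^{2u+\delta/5-\delta/3}\mu_x(\R)$. Their contribution is negligible, as $\E\mu_x(\R)\le C\sqrt T$.

For $x_j>L-\delta/3$ with $r_j\le\alpha$, we have $|L-u-x_j|\le\delta$. Use Proposition \ref{prop:profile}(a) and the inequality $(1\wedge a)^2\le2\bar a^2+2|a-\bar a|$, with $\bar a$ the deterministic approximation of $V^l$. Given $x$, the square in (\ref{Q}) has mean at most $Ce^{2u}(r_j^2+\eps r_j)$ on $\G^l$. The total contribution of these $j$ is at most
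$$C\,\E\int_{r\le\alpha}r^2\nu(dr)+C\eps\,\E R''\le(C\alpha+o(1))/T,$$
by Lemma \ref{lem:weights}.
\end{proof}

\begin{lem}\label{lem:start}
For $t=t_N-2n-1$, we have $\P(i_1(t)=i_2(t))\to0$.
\end{lem}
\begin{proof}
Put each particle of time $t$ in $B$ according to an independent fair coin. Restart the process at time $t$ and centre it $2n$ steps later. By Lemma \ref{lem:weights} and (\ref{R}), $\max_jr_j(t)\to0$ and $R\to1$ in probability. Hence $p\to1/2$ in probability.

Given $B$ and $\F_{t_N-1}$, a site of the plane $t_N$ descends from $B$ with probability at least $\int e^{-z}w^B(z)H(z)dz$, where $w^B$ and $H$ refer to time $t_N-1$. Restrict the integral to a large bounded interval around $\log(\rho\psi(L))$. Proposition \ref{prop:profile}(a) and (d) show that it is at least $1/2-o(1)$ in probability. The same holds for the complement of $B$, so the conditional probability tends to $1/2$.

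By conditional independence, $\P(i_1(t),i_2(t)\in B)\to1/4$. As the coins are independent of the genealogy, this probability equals $\frac14+\frac14\P(i_1(t)=i_2(t))$.
\end{proof}

\subsection{Convergence to the Coalescent}

\begin{proof}[Proof of Theorem \ref{teo:tree}]
Fix $s_0>0$ and $\alpha\in(0,1)$. We consider the times $t\in[t_N-s_0T,\,t_N-2n-1]$, and call $(j,t)$ \emph{large} if $r_j(t)>\alpha$. By Lemmas \ref{lem:small} and \ref{lem:start}, all mergers in the last $s_0T$ generations occur at large particles, except with probability $Cb^2s_0\alpha+o(1)$.

Given $\F_{t-1}$, the large weights at time $t$ form a binomial point process. Its intensity is the restriction of $\nu$ to $(\alpha,\infty)$, which has mass $O(\eps)$. By Lemma \ref{lem:weights}, its total variation distance from a Poisson process of intensity $T^{-1}r^{-2}1_{r>\alpha}dr$ has mean $o(1/T)$. Coupling step by step, the points $((t_N-t)/T,\,r_j(t))$ of the large particles converge to a Poisson process of intensity $ds\,r^{-2}dr$ on $[0,s_0]\times(\alpha,\infty)$. Their expected number is bounded. With probability tending to one, their times are more than $n+1$ apart. This last event belongs to $\mathcal X$, and we work on it.

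At each time $t$ with a large particle, let $B$ consist of the particle of greatest weight $r$. Given $\F_{t-1}$ and the weight of any specified particle, the sum of the other weights tends to one in probability, uniformly, because $|m|+\beta\le C\eps$. So with probability tending to one, the number $p$ of Lemma \ref{lem:capture} equals $r/(1+r)+o(1)$ for every large particle.

For each such $t$, list the distinct ancestral lines present at time $t+n+1$ in the order of their least labels, and record which of them pass through $B$. Complete this record to a vector in $\{0,1\}^b$ with independent Bernoulli$(p)$ variables. Under the conditioning of Lemma \ref{lem:capture}, the coordinates are independent, and the law of the vector is within $\sum_l|q_l-p|$ of the product Bernoulli$(p)$ law.

The vectors attached to later large particles depend only on $\mathcal X$, on their own extra variables, and on the parents in planes after $t+n+1$. We can therefore reveal the vectors in decreasing order of time. By Lemma \ref{lem:capture}, the sum of the errors tends to zero in mean. Thus, given $\mathcal X$ and up to an error $o(1)$ in probability, the vectors are independent, with i.i.d.\ Bernoulli$(r/(1+r))$ coordinates.

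The map $r\mapsto p=r/(1+r)$ sends $r^{-2}dr$ to $p^{-2}dp$. We have obtained the Poisson construction of the Bolthausen--Sznitman coalescent \cite{Pi}: at each point $(s,p)$ of a Poisson process of intensity $ds\,p^{-2}dp$, every block takes part in a merger independently with probability $p$. Only the points with $p\le\alpha/(1+\alpha)$ are missing. They cause a merger before time $s_0$ with probability at most $b^2s_0\alpha$. Letting $N\to\infty$ and then $\alpha\to0$ finishes the proof.
\end{proof}

\section{Conclusion and examples}\label{sec:concl}

For the standard exponential law, $\sigma=L+\log(1+\sigma)$, $v_N^*=1+\sigma$ and $\lambda=\sigma/(1+\sigma)$. Moreover $k(z)=\sigma^{-1}e^{-1-z/\sigma}$ for $z\ge-\sigma$, so the kernel in (\ref{eigen}) has rank one. We find $\psi(x)\propto e^{x/\sigma}$, $\rho=L/(e\sigma)$, $T=L$ and $\kappa_N\to0$. Theorems \ref{teo:speed} and \ref{teo:fluct} then give exactly (\ref{gumbel}). The formulas of the solvable model thus hold for exponential disorder, including the constant $1-\gamma$.

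Next, let $\xi$ have a density proportional to $e^{-U}$, with $U$ as in the table below. In each case Laplace's method gives $L\sim U(x)$ and $\sigma^2\sim U'(x)^2/U''(x)$, where $U'(x)=\lambda$. Assumption (A) holds and (\ref{diffusive}) applies.
$$\begin{array}{l|l|l|l}
U(x)&\text{parameter}&\sigma_N^2\sim&\pi^2T_N\sim\\\hline
x-x^a\ \text{ on }(0,\infty)&0<a<1&L^{2-a}/(a(1-a))&a(1-a)L^{1+a}\\
|x|^a\ \text{ on }\R&a>1&aL/(a-1)&(1-1/a)L^2\\
|\log(1-x)|^a\ \text{ on }(0,1)&a>1&aL^{1-1/a}&L^{2+1/a}/a
\end{array}$$
Every exponent in $[1,3)$ occurs, while the limiting processes stay the same.

We saw that $1/T$ is the derivative of $\log\rho$ with respect to the length of the interval. The term $\log T_N/T_N$ in (\ref{speed}) therefore amounts, to first order, to widening the front from $\log N$ to $\log N+\log T_N$. This generalizes the widening by $3\log\log N$ predicted in \cite{BDMM06}; for Gaussian disorder the factor $3$ becomes $2$.

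Assumption (A) excludes laws such as the uniform one, for which $\sigma_N$ stays bounded \cite{CC}. There the ends of the front cannot be located up to $o(\sigma_N)$, and our proof does not apply. We expect the same limits, on the time scale $(\log N)^3$ suggested by (\ref{diffusive}).

\end{document}
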